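\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Al}{\mathcal{A}_{\mathrm{loc}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Return to equilibrium with a point contact]
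{Return to equilibrium for the Hubbard and Heisenberg models with a point contact}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hubbard model on $\Z^d$, joined at one site to a semi-infinite
wire of free fermions. Return to equilibrium is known for free lattice fermions
and for small localized perturbations of them. Here the interaction fills the
whole lattice and has arbitrary nonzero strength, while the contact may be
arbitrarily weak and the band of the wire arbitrarily narrow. We show that, in
every dimension, for every bounded potential and at every positive temperature,
each pure phase returns to equilibrium, and that its Liouvillean is purely
absolutely continuous apart from a simple eigenvalue at zero. The same holds for
the Heisenberg model in an arbitrary bounded field with a Kondo contact. The main
step is a causality argument for the operators at the contact. It shows that the
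incoming and outgoing fields determine these operators at all frequencies,
including those which the wire does not carry.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of an infinite interacting quantum lattice
system, called the sample, which touches an ideal wire at one point. The wire is
the half-line $\N=\{1,2,\dots\}$. It carries free fermions with annihilation
operators $b_{n\sigma}$, $\sigma\in\{\up,\dn\}$, and its first site is joined to
a fermionic site $c_\sigma$ of the sample. The formal Hamiltonian is
\begin{equation}\label{E:H}
\begin{split}
H=H_S&+\sum_{\sigma}\sum_{n\ge1}\Big(\kappa\,(b^*_{n\sigma}b_{n+1,\sigma}
+b^*_{n+1,\sigma}b_{n\sigma})+\varepsilon\, b^*_{n\sigma}b_{n\sigma}\Big)\\
&+\lambda\sum_\sigma\big(c_\sigma^*b_{1\sigma}+b_{1\sigma}^*c_\sigma\big).
\end{split}
\end{equation}
Throughout the paper $\kappa>0$, $\varepsilon\in\R$ and
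$\lambda\in\R\setminus\{0\}$ are arbitrary. The band of the wire is the interval
$$I_0=(\varepsilon-2\kappa,\varepsilon+2\kappa).$$

Our main example of a sample is the Hubbard model on $\Z^d$,
\begin{equation}\label{E:Hubbard}
H_S=-\sum_\sigma\sum_{|x-y|=1}a^*_{x\sigma}a_{y\sigma}
+\sum_{x,\sigma}v(x)\,n_{x\sigma}+U\sum_x n_{x\up}n_{x\dn},
\qquad c_\sigma=a_{0\sigma}.
\end{equation}
Here $n_{x\sigma}=a^*_{x\sigma}a_{x\sigma}$, $|x|=|x_1|+\dots+|x_d|$, and
$v:\Z^d\to\R$ is bounded. A chemical potential can be absorbed in $v$ and
$\varepsilon$. The second example is the anisotropic Heisenberg model of any spin
$s\ge\frac12$, with a Kondo coupling to one additional fermionic site $c_\sigma$:
\begin{equation}\label{E:Heis}
\begin{split}
H_S={}&\frac12\sum_{|x-y|=1}\sum_{j=1}^3J_jS_x^jS_y^j
+\sum_x\sum_{j=1}^3v_j(x)S^j_x+\varepsilon\sum_\sigma c_\sigma^*c_\sigma\\
&+\frac12\sum_{|x|\le1}w_x\Big(S_x^3(c_\up^*c_\up-c_\dn^*c_\dn)
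+S_x^+c_\dn^*c_\up+S_x^-c_\up^*c_\dn\Big).
\end{split}
\end{equation}
Here $S^\pm=S^1\pm iS^2$, the coefficients are real, and the fields $v_j$ are
bounded.

A thermal equilibrium state \emph{returns to equilibrium} if all its normal
perturbations relax back to it as $t\to\pm\infty$. This is the quantum form of
mixing. Proving it for interacting systems is an old problem, see Robinson
\cite{R} and \cite[Section 5.4]{BR}. The related question of asymptotic
abelianness for the Heisenberg model is on Simon's list \cite{Si}.

For free fermions and the XY chain the problem reduces to one-particle spectral
theory, and bound states are an obstruction \cite{A}. The scattering approach of
\cite{R} was carried out for locally interacting fermions by Botvich and Malyshev
\cite{BM}, and developed in \cite{AiM,FMU,JOP,CMP}. These papers sum a Dyson
series, which requires the interaction to be small and localized. The spectral
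approach \cite{JP1,BFS,DJ} treats a finite system weakly coupled to a free field,
under a Fermi golden rule condition. For classical systems with finitely many
degrees of freedom, Jak\v si\'c and Pillet \cite{JP2} obtained mixing at
arbitrary coupling to a wave field. Narnhofer and Thirring \cite{NT} derived
mixing properties of certain continuum models from Galilei invariance, a symmetry
which \eqref{E:H} does not have.

These results do not apply to \eqref{E:H}, and we know of no published result
that does. The interaction is extensive, there is no small parameter, and the
sample may have several phases. Moreover, a local transition in the sample may
exchange much more energy than any fixed number of particles in the wire can
carry. The question is of particular interest for disordered samples. An isolated,
strongly disordered chain is expected to be many-body localized and to have
quasi-local integrals of motion \cite{BAA,I}. The effect of a bath at one point
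of such a system has been studied heuristically and numerically in
\cite{DH,LHD}.

\medskip
\noindent{\bf Notation.} We denote by $\Al$ the $*$-algebra of polynomials in the
fermion and spin operators, and by $\cA$ its $C^*$-completion. Spin operators
commute with fermion operators. The parity automorphism $\theta$ changes the sign
of the fermion operators and fixes the spins. An element $A$ is even or odd if
$\theta(A)=A$ or $\theta(A)=-A$, respectively. For odd $\psi$ and arbitrary $A$
we put
$$[\psi,A]_\theta=\psi A-\theta(A)\psi .$$
This vanishes if $\psi$ and $A$ are supported on disjoint sets of sites, and
\begin{equation}\label{E:adj}
\big([\psi^*,A]_\theta\big)^*=-[\psi,\theta(A^*)]_\theta .
\end{equation}
We write $\{\cdot,\cdot\}$ for the anticommutator, and
$b^*_\sigma(f)=\sum_nf(n)b^*_{n\sigma}$, so that
$\|b^*_\sigma(f)\|=\|f\|_{\ell^2}$. The operator $a_\sigma^*(f)$ is defined in
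the same way. The indicator function of a set $O$ or a point $x$ is $\one_O$ or
$\one_x$. Finally, $\hat g(t)=\int e^{-itE}g(E)\,dE$.

\medskip
We first recall the standard facts on the dynamics and the equilibrium states. See
\cite[Sections 5.3 and 6.2]{BR}, and \cite{AM,NSY} for the fermionic setting.

\begin{proposition}\label{P:standard}
The derivation $\delta(A)=i[H,A]$ maps $\Al$ to itself. Its closure generates a
strongly continuous group $\tau^t$ of automorphisms of $\cA$, which commutes with
$\theta$. For every $\beta\ge0$ there are $\beta$-KMS states, that is,
$\tau$-invariant states $\omega$ such that
\begin{equation}\label{E:KMS}
\omega(BA)=\omega(A\,\tau^{i\beta}(B))
\end{equation}
for all $A\in\cA$ and all $B$ which are entire for $\tau$. They form a weak-$*$
compact convex set.

Let $\omega$ be an extreme point of this set, $(\cH,\pi,\Omega)$ its GNS
representation, and $\cM=\pi(\cA)''$. Define the Liouvillean $L$ by
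$e^{itL}\pi(A)\Omega=\pi(\tau^t(A))\Omega$. Then $\cM\cap\cM'=\C1$, the vector
$\Omega$ is cyclic and separating for $\cM$, and its modular operator is
$e^{-\beta L}$.
\end{proposition}

The extremal KMS states are the \emph{pure phases}. We omit $\pi$ from the
notation and write $\cJ$ for the modular conjugation. A state is $\omega$-normal
if it is given by a density matrix on $\cH$. Our results are the following two
theorems.

\begin{theorem}[Hubbard model]\label{T:Hubbard}
Let $H_S$ be given by \eqref{E:Hubbard}, with $d\ge1$ and $U\ne0$. Let
$\beta\ge0$ and let $\omega$ be an extremal $\beta$-KMS state of \eqref{E:H}.
Then the spectrum of $L$ on $\Omega^\perp$ is purely absolutely continuous.
Moreover, for every $\omega$-normal state $\varrho$ and all $A,B\in\cA$,
\begin{equation}\label{E:RTE}
\lim_{t\to\pm\infty}\varrho(\tau^t(A))=\omega(A),\qquad
\lim_{t\to\pm\infty}\omega(B\,\tau^t(A))=\omega(B)\,\omega(A).
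\end{equation}
\end{theorem}

\begin{theorem}[Heisenberg model]\label{T:Heis}
Let $H_S$ be given by \eqref{E:Heis}, with $d\ge1$. Assume that at least two of
$J_1,J_2,J_3$ are nonzero, and that the $2d+1$ numbers $w_x$ are nonzero and
distinct. Then the conclusions of Theorem \ref{T:Hubbard} hold for every
$\beta\ge0$ and every extremal $\beta$-KMS state.
\end{theorem}

The contact is a bounded perturbation. Hence every pure phase of the system
without contact is normal with respect to a pure phase of \eqref{E:H}
\cite[Section 5.4.1]{BR}, and may serve as the initial state $\varrho$. The
theorems also show that $\tau^t(A)=e^{iEt}A$ with $A\in\cA$ forces $A\in\C1$. So
no quasi-local integral of motion exists in the presence of the wire, however
strong the disorder.

The assumption $U\neq0$ cannot be dropped. If $U=0$ and $v$ is a large multiple
of $\one_0$, the one-particle Hamiltonian has an eigenvector, and the occupation
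number of this mode is conserved. We obtain no rate of convergence, and we make
no claim about the isolated sample, $\lambda=0$.

The proof is organized around the time dependence of the single operator
$\tau^t(c_\sigma)$. By Duhamel's formula, the difference of the outgoing and
incoming fields of the wire is the part of $\tau^t(c^*_\sigma)$ with frequencies
in $I_0$. The difficulty is to reach the other frequencies. The commutator of an
incoming field with a local observable is an integral over a half-line in time,
so its Fourier transform has a unique continuation property. We deduce that each
commutator with $c_\sigma$ or $c_\sigma^*$ lengthens the interval of accessible
frequencies by $|I_0|$. When $U\ne0$, the operator $c_\sigma$ is itself an
iterated commutator of arbitrarily high order, and all frequencies are reached.

Several tools are classical. The asymptotic fields are the M\o ller morphisms of
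\cite{R}. Expressing commutators with incoming fields through retarded commutators
goes back to \cite{GLZ}, and the spaces in Section 3 are Arveson spectral
subspaces \cite{Ar} taken in a quotient. The passage from local decay to absolute
continuity is a variant of Kato's smoothness argument \cite{K}. The induction over
lattice sites in Section 4 is related to the controllability argument of
\cite{BBBG}.

In Section 2 we construct the asymptotic fields and reduce the theorems to a
statement about their commutant. Section 3 contains the causality argument. In
Section 4 we show that the commutant is trivial and conclude. Up to and including
Proposition \ref{P:widen}, the arguments apply to both samples.

\section{Asymptotic fields, local decay, and mixing criterion}

We use two classical uniqueness theorems.
\begin{itemize}
\item[(U1)] (F.~and M.~Riesz, \cite[Section 8.2]{Ru}.) A finite complex measure
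on $\R$ whose Fourier transform vanishes on a half-line is absolutely continuous.
\item[(U2)] (\cite[Chapter 2]{SW}.) If a tempered distribution on $\R$ is
supported in a half-line and its Fourier transform vanishes on a nonempty open
interval, then it is zero.
\end{itemize}

Let $h$ be the operator on $\ell^2(\N)$ given by
$$(hf)(n)=\kappa f(n-1)+\kappa f(n+1)+\varepsilon f(n),\qquad f(0)=0,$$
and write $f_t=e^{ith}f$. From \eqref{E:H},
\begin{equation}\label{E:eom}
\delta(b_\sigma^*(f))=i\,b^*_\sigma(hf)+i\lambda f(1)\,c_\sigma^* .
\end{equation}
This holds for finitely supported $f$, and then for all $f\in\ell^2(\N)$ because
the generator is closed.

There are real polynomials $p_n$ with $\one_n=p_n(h)\one_1$. The spectral measure
of the cyclic vector $\one_1$ is carried by $I_0$ and has the density
$$\nu(E)=(2\pi\kappa^2)^{-1}\sqrt{4\kappa^2-(E-\varepsilon)^2},$$
which is smooth and positive on $I_0$. Hence
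$$\cD=\{F(h)\one_1:\ F\in C_c^\infty(I_0)\}$$
is dense in $\ell^2(\N)$, and it is invariant under $e^{izh}$ for $z\in\C$. For
$f=F(h)\one_1\in\cD$ we have
\begin{equation}\label{E:trace}
\varphi_f(t):=f_{-t}(1)=\widehat{F\nu}(t),\qquad
f_{-t}(n)=p_n(i\partial_t)\varphi_f(t).
\end{equation}
In particular $t\mapsto f_t(n)$ is a Schwartz function for each $n$.

\begin{proposition}[asymptotic fields]\label{P:fields}
For $f\in\cD$ the following limits exist in norm:
\begin{equation}\label{E:Duhamel}
b^*_{\pm,\sigma}(f):=\lim_{t\to\pm\infty}\tau^t(b_\sigma^*(f_{-t}))
=b^*_\sigma(f)+i\lambda\int_0^{\pm\infty}\varphi_f(r)\,\tau^r(c_\sigma^*)\,dr .
\end{equation}
Denote their adjoints by $b_{\pm,\sigma}(f)$.
\begin{itemize}
\item[(1)] For each sign, these operators are odd and satisfy the canonical
anticommutation relations. They are entire for $\tau$, with
$$\tau^z(b^*_{\pm,\sigma}(f))=b^*_{\pm,\sigma}(e^{izh}f),\qquad
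\tau^z(b_{\pm,\sigma}(f))=b_{\pm,\sigma}(e^{i\bar zh}f).$$
\item[(2)] Let $\psi$ be $b^*_{\pm,\sigma}(f)$ or $b_{\pm,\sigma}(f)$. For all
$A\in\Al$ and $N\ge0$,
$$\|[\tau^t(\psi),A]_\theta\|\le C_{f,A,N}(1+|t|)^{-N}
\qquad\text{if }\mp t\ge0 .$$
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{E:eom}, the derivative of $\tau^t(b^*_\sigma(f_{-t}))$ is
$i\lambda\varphi_f(t)\tau^t(c^*_\sigma)$, which is integrable. This gives
\eqref{E:Duhamel}. Parity and the anticommutation relations pass to norm limits.
The formulas in (1) follow for real $z$ by a shift of $t$ in the limit, and their
right-hand sides are entire functions of $z$.

For (2), take first $\psi=b^*_{-,\sigma}(f)$ and $t\ge0$. Since
$\varphi_{f_t}(r)=\varphi_f(r-t)$,
$$\|\tau^t(\psi)-b^*_\sigma(f_t)\|\le|\lambda|\int_{-\infty}^{-t}|\varphi_f(r)|\,dr .$$
Also $[b^*_\sigma(f_t),A]_\theta=\sum_nf_t(n)[b^*_{n\sigma},A]_\theta$, where only
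the finitely many $n$ in the support of $A$ contribute. Both expressions decay
rapidly by \eqref{E:trace}. The other sign is symmetric, and the adjoints are
covered by \eqref{E:adj}.
\end{proof}

We call the operators $b^*_{\pm,\sigma}(f)$ and $b_{\pm,\sigma}(f)$, $f\in\cD$,
the \emph{asymptotic fields}. Let $\cN\subset\cA$ be the unital $C^*$-algebra
generated by all of them, with both signs. It is invariant under $\tau^t$ and
$\theta$. In particular
\begin{equation}\label{E:Ninv}
\delta(\cN\cap\Al)\subset\cN .
\end{equation}
The asymptotic fields are linear combinations of the self-adjoint unitaries
\begin{equation}\label{E:Maj}
\gamma=b_{\pm,\sigma}(f)+b^*_{\pm,\sigma}(f),\qquad f\in\cD,\quad\|f\|=1 .
\end{equation}

From now on $\omega$ is a fixed extremal $\beta$-KMS state. We need two
consequences of the KMS condition.

\begin{lemma}\label{L:right}
For entire $R\in\cA$, the operator $R^\sharp=\cJ\tau^{i\beta/2}(R^*)\cJ$ belongs
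to $\cM'$, depends linearly on $R$, and satisfies $R^\sharp\Omega=R\Omega$. For
$R\in\Al$, $Z\in\cM$ and $\alpha>0$,
\begin{equation}\label{E:right}
\|ZR\Omega\|\le\alpha^{-1}\|Z\|\,\|\delta(R)\|
+e^{\alpha^2\beta^2/4}\|R\|\,\|Z\Omega\| .
\end{equation}
\end{lemma}

\begin{proof}
We have $\cJ\cM\cJ=\cM'$ and
$R^\sharp\Omega=\cJ e^{-\beta L/2}R^*\Omega=R\Omega$. For $R\in\Al$ let
$$R_\alpha=\frac{\alpha}{\sqrt\pi}\int e^{-\alpha^2t^2}\tau^t(R)\,dt .$$
This element is entire, $\|R-R_\alpha\|\le\alpha^{-1}\|\delta(R)\|$, and
$\|R_\alpha^\sharp\|\le e^{\alpha^2\beta^2/4}\|R\|$. Since
$ZR_\alpha\Omega=R_\alpha^\sharp Z\Omega$, we get \eqref{E:right}.
\end{proof}

\begin{lemma}\label{L:even}
The state $\omega$ satisfies $\omega\circ\theta=\omega$.
\end{lemma}

\begin{proof}
Take $\gamma$ as in \eqref{E:Maj} with the minus sign, and put
$\gamma_t=\tau^t(\gamma)$ and $C_t=\gamma_t\,\tau^{i\beta}(\gamma_t)$. By
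\eqref{E:KMS},
$$\omega(\gamma_tA\gamma_t)=\omega(AC_t)\quad(A\in\Al),\qquad\omega(C_t)=1 .$$
Let $t\to+\infty$. Proposition \ref{P:fields} gives
$\gamma_tA\gamma_t\to\theta(A)$ and $[C_t,A]\to0$ in norm. The family $C_t$ is
bounded, and each of its weak limit points lies in $\cM\cap\cM'=\C1$. Hence
$C_t\to1$ weakly, and $\omega(\theta(A))=\omega(A)$.
\end{proof}

By Lemma \ref{L:even}, the formula $\Theta A\Omega=\theta(A)\Omega$ defines a
self-adjoint unitary which commutes with $L$. We extend $\theta$ to $\cM$ by
$\theta(X)=\Theta X\Theta$. We say that $X\in\cM$ is \emph{non-radiating} if it is
even or odd and
$$[\psi,X]_\theta=0\qquad\text{for every asymptotic field }\psi .$$
In that case $X^*$ is non-radiating too, $X$ commutes with the even elements of
$\cN$, and $[\psi,X]_\theta=0$ for all odd $\psi\in\cN$.

\begin{proposition}[mixing criterion]\label{P:criterion}
Assume that every non-radiating operator is a multiple of the identity. Then $L$
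is purely absolutely continuous on $\Omega^\perp$, and \eqref{E:RTE} holds.
\end{proposition}

\begin{proof}
Let $P_{\rm s}$ be the projection onto the singular subspace of $L$, including the
eigenvectors. For an asymptotic field $\psi$, consider the bounded operator
$D=\psi-\psi^\sharp\Theta$. We first show that
\begin{equation}\label{E:DP}
DP_{\rm s}=0 .
\end{equation}
We have $DA\Omega=[\psi,A]_\theta\,\Omega$ for $A\in\cA$, and therefore
$$\|De^{-itL}A\Omega\|\le\|[\tau^t(\psi),A]_\theta\| .$$
Fix $A\in\Al$ and $\eta\in\cH$. Let $m$ be the complex spectral measure of $L$
associated with the vectors $D^*\eta$ and $A\Omega$. Then
$$\partial_t^k\hat m(t)=(-1)^k\la\eta,De^{-itL}\delta^k(A)\Omega\ra .$$
By Proposition \ref{P:fields}(2), all these derivatives decay rapidly on one
half-line, the same for all $k$. So there is a Schwartz function $u$ such that
$\hat u=\hat m$ on that half-line. By (U1), applied to $m-u\,dE$, the measure $m$
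is absolutely continuous. Its singular part has total mass
$\la D^*\eta,P_{\rm s}A\Omega\ra$, which must then be zero. As $\eta$ and $A$ are
arbitrary, \eqref{E:DP} follows.

The range of $P_{\rm s}$ is the closed span of its vectors $\xi$ which have bounded
spectral support for $L$ and satisfy $\Theta\xi=p\xi$ with $p=\pm1$. Fix such a
vector. By \eqref{E:DP},
\begin{equation}\label{E:central}
\gamma^\sharp\xi=p\,\gamma\xi\qquad\text{for all $\gamma$ in \eqref{E:Maj}.}
\end{equation}
Define $T_0$ on the dense domain $\cM'\Omega$ by $T_0Y\Omega=Y\xi$, $Y\in\cM'$.
The vector $\xi$ lies in the domain of the Tomita operator
$\cJ e^{-\beta L/2}$, whose adjoint maps $Y\Omega$ to $Y^*\Omega$ for
$Y\in\cM'$. With $\xi'=\cJ e^{-\beta L/2}\xi$ this gives
$$\la Y'\Omega,T_0Y\Omega\ra=\la Y'\xi',Y\Omega\ra\qquad(Y,Y'\in\cM').$$
Thus $T_0$ is closable. Its closure $T$ commutes with the unitaries of $\cM'$.

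The domain $\cM'\Omega$ is invariant under $\Theta$ and under $\gamma$, because
$\Theta\cM'\Theta=\cM'$ and $\gamma Y\Omega=Y\gamma^\sharp\Omega$. Using
\eqref{E:central}, we find
$$T_0\gamma Y\Omega=Y\gamma^\sharp\xi=p\,\gamma T_0Y\Omega,\qquad
T_0\Theta Y\Omega=\Theta Y\Theta\xi=p\,\Theta T_0Y\Omega .$$
Hence $\gamma T\gamma=\Theta T\Theta=pT$. The bounded operator
$X=T(1+T^*T)^{-1/2}$ therefore belongs to $\cM$ and satisfies
$\gamma X\gamma=\theta(X)=pX$. So $X$ is non-radiating, and by assumption it is a
scalar. Then $T$ is a scalar and $\xi=T\Omega\in\C\Omega$. This proves the first
assertion.

By the Riemann--Lebesgue lemma, $e^{itL}$ converges weakly to the projection onto
$\Omega$ as $t\to\pm\infty$. For $Y,Y'\in\cM'$ and $A\in\cA$ it follows that
$$\la Y\Omega,\tau^t(A)Y'\Omega\ra=\la (Y')^*Y\Omega,e^{itL}A\Omega\ra
\longrightarrow\la Y\Omega,Y'\Omega\ra\,\omega(A).$$
The family $\tau^t(A)$ is bounded, so it converges $\sigma$-weakly to
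$\omega(A)1$. This gives \eqref{E:RTE}.
\end{proof}

\section{Frequencies outside the band}

In this section we prove that $c_\sigma\in\cN$. The argument takes place in $\cA$
and does not involve a state. For $g\in C_c^\infty(\R)$ and $A\in\cA$ let
$$\tau_g(A)=\int\hat g(t)\,\tau^t(A)\,dt .$$
For a nonempty open interval $I$, possibly unbounded, define
$$\cG(I)=\{A\in\cA:\ \tau_g(A)\in\cN\text{ for all }g\in C_c^\infty(I)\}.$$

\begin{lemma}\label{L:G}
The spaces $\cG(I)$ have the following properties.
\begin{itemize}
\item[(1)] $\cG(I)$ is a closed subspace which contains $\cN$ and is invariant
under $\tau^t$ and $\theta$. Moreover $\delta(\cG(I)\cap\Al)\subset\cG(I)$ and
$\cG(I)^*=\cG(-I)$.
\item[(2)] If $A\in\cG(I_n)$ for intervals $I_n$ increasing to $\R$, then
$A\in\cN$.
\item[(3)] $c_\sigma^*\in\cG(I_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (1) follows from the invariance of $\cN$ and from
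$\tau_g(A)^*=\tau_{\tilde g}(A^*)$, where $\tilde g(E)=\overline{g(-E)}$. In (2)
we have $\tau_g(A)\in\cN$ for all $g\in C_c^\infty(\R)$. If $g(0)=1/(2\pi)$, then
$\tau_{g(\cdot/R)}(A)\to A$ as $R\to\infty$, so $A\in\cN$. For (3), formulas
\eqref{E:trace} and \eqref{E:Duhamel} give
$$b^*_{+,\sigma}(f)-b^*_{-,\sigma}(f)=i\lambda\,\tau_{F\nu}(c_\sigma^*),
\qquad f=F(h)\one_1,$$
and $F\nu$ ranges over all of $C_c^\infty(I_0)$.
\end{proof}

The next lemma expresses the additivity of frequencies.

\begin{lemma}\label{L:add}
Let $A\in\cG(I)$, $f=F(h)\one_1\in\cD$, and $g\in C_c^\infty(\R)$. If
$\supp g-\supp F\subset I$, then
$$\tau_g\big([b^*_{-,\sigma}(f),A]_\theta\big)\in\cN .$$
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $\supp F$ and
$\supp g-\supp\chi\subset I$. By Fourier inversion,
$$f_t=\chi(h)f_t=\frac1{2\pi}\int\hat\chi(r-t)\,f_r\,dr .$$
We also have $\hat g(t)\hat\chi(r-t)=\hat g_r(t)$, where
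$$g_r(E)=\int g(E+E')\chi(E')e^{-irE'}\,dE'$$
belongs to $C_c^\infty(I)$. By Proposition \ref{P:fields}(1) and Fubini's theorem,
\begin{align*}
\tau_g\big([b^*_{-,\sigma}(f),A]_\theta\big)
&=\int\hat g(t)\,[b^*_{-,\sigma}(f_t),\tau^t(A)]_\theta\,dt\\
&=\frac1{2\pi}\int[b^*_{-,\sigma}(f_r),\tau_{g_r}(A)]_\theta\,dr .
\end{align*}
The last integral converges absolutely, and its integrand lies in $\cN$.
\end{proof}

We now come to the main step. It replaces the asymptotic field in Lemma
\ref{L:add} by the local operator $c^*_\sigma$, whose frequencies are not
confined to $I_0$.

\begin{proposition}[enlargement of the frequency interval]\label{P:widen}
Let $A\in\cG(I)\cap\Al$. Then
\begin{gather*}
[c_\sigma^*,A]_\theta,\ \ [\delta(c_\sigma^*),A]_\theta\ \in\ \cG(I+I_0),\\
[c_\sigma,A]_\theta,\ \ [\delta(c_\sigma),A]_\theta\ \in\ \cG(I-I_0).
\end{gather*}
\end{proposition}

\begin{proof}
We claim that
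\begin{equation}\label{E:ret}
[\tau^r(c_\sigma^*),A]_\theta\in\cG(I+I_0)\qquad\text{for all }r\le0 .
\end{equation}
Fix $E_1\in I$ and $E_2\in I_0$. Choose $\rho>0$ so that
$$(E_1-2\rho,E_1+2\rho)\subset I,\qquad V:=(E_2-\rho,E_2+\rho)\subset I_0 .$$
Let $g\in C_c^\infty(E_1+V)$, and let $\ell$ be a bounded linear functional on
$\cA$ which vanishes on $\cN$. Put
$$k(r)=\ell\big(\tau_g([\tau^r(c^*_\sigma),A]_\theta)\big),\qquad
k_n=\ell\big(\tau_g([b^*_{n\sigma},A]_\theta)\big).$$
The function $k$ is bounded and continuous. Since $A$ is local, only finitely many
of the numbers $k_n$ are nonzero. Therefore
$$\Lambda(\varphi)=\sum_nk_n\,\big(p_n(i\partial)\varphi\big)(0)
-i\lambda\int_{-\infty}^0k(r)\varphi(r)\,dr$$
defines a tempered distribution supported in $(-\infty,0]$.

Let $F\in C_c^\infty(V)$ and $f=F(h)\one_1$. By \eqref{E:trace} and
\eqref{E:Duhamel},
$$\Lambda\big(\widehat{F\nu}\big)
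=\ell\big(\tau_g([b^*_{-,\sigma}(f),A]_\theta)\big).$$
We have $\supp g-\supp F\subset(E_1-2\rho,E_1+2\rho)\subset I$, so the right-hand
side is zero by Lemma \ref{L:add}. As $F\nu$ ranges over $C_c^\infty(V)$, the
Fourier transform of $\Lambda$ vanishes on $V$. By (U2), $\Lambda=0$. Since
$\lambda\neq0$, testing against functions supported in $(-\infty,0)$ and using
continuity gives $k(r)=0$ for $r\le0$.

By the Hahn--Banach theorem,
$\tau_g([\tau^r(c^*_\sigma),A]_\theta)\in\cN$ for $r\le0$. This holds for every
$g$ supported in a sufficiently small neighborhood of an arbitrary point $E_1+E_2$
of $I+I_0$. A partition of unity now gives \eqref{E:ret}.

The first line of the proposition follows by taking the value and the left
derivative of \eqref{E:ret} at $r=0$. For the second line, apply the first to
$\theta(A^*)\in\cG(-I)$ and take adjoints, using \eqref{E:adj}.
\end{proof}

We now use the interaction. Note that $I_0-I_0=(-4\kappa,4\kappa)$.

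\begin{proposition}[the contact, Hubbard model]\label{P:contactHub}
Under the assumptions of Theorem \ref{T:Hubbard}, $\cN$ contains $c_\sigma$ and
all $b_{n\sigma}$.
\end{proposition}

\begin{proof}
From \eqref{E:H} and \eqref{E:Hubbard},
$$-i\delta(c^*_\up)=\big(v(0)+Un_{0\dn}\big)c^*_\up
-\sum_{|x|=1}a^*_{x\up}+\lambda b^*_{1\up}.$$
Hence $[c_\up,\delta(c_\up^*)]_\theta=i(v(0)+Un_{0\dn})$, and
\begin{equation}\label{E:triple}
\big[c^*_\dn,[c_\up,\delta(c^*_\up)]_\theta\big]_\theta=-iU\,c^*_\dn .
\end{equation}
Suppose that $c_\up^*\in\cG(I)$. Then $\delta(c^*_\up)\in\cG(I)$ by Lemma
\ref{L:G}(1). We apply Proposition \ref{P:widen} twice in \eqref{E:triple}. Since
$U\ne0$, we obtain
$$c_\dn^*\in\cG\big(I+(-4\kappa,4\kappa)\big).$$
The same holds with the spins exchanged. Starting from Lemma \ref{L:G}(3), we
find by induction that $c^*_\sigma\in\cG(I_0+(-4m\kappa,4m\kappa))$ for all
$m\ge1$ and both spins. By Lemma \ref{L:G}(2), $c_\sigma^*\in\cN$.

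Now \eqref{E:Duhamel} shows that $b^*_\sigma(f)\in\cN$ for $f\in\cD$, and $\cD$
is dense in $\ell^2(\N)$.
\end{proof}

For the spin system we use the following remark. Let $\cA_x$ be the full matrix
algebra generated by $S_x^1,S_x^2,S_x^3$, and suppose $\cA_x\subset\cN$. If
$A_j\in\cA_x$ are linearly independent and $B_j$ commute with $\cA_x$, then
\begin{equation}\label{E:slice}
\sum_jA_jB_j\in\cN\quad\Longrightarrow\quad B_j\in\cN\ \text{ for all }j .
\end{equation}
Indeed, let $e_{kl}$ be matrix units of $\cA_x$. The map
$Y\mapsto\sum_me_{mk}Ye_{lm}$ preserves $\cN$ and sends $\sum_jA_jB_j$ to
$\sum_j(A_j)_{kl}B_j$.

\begin{proposition}[the contact, Heisenberg model]\label{P:contactHeis}
Under the assumptions of Theorem \ref{T:Heis}, $\cN$ contains $c_\sigma$, all
$b_{n\sigma}$, and $\cA_x$ for $|x|\le1$.
\end{proposition}

\begin{proof}
For $m\ge1$ let $\Sigma_m^j=\sum_{|x|\le1}w_x^mS_x^j$. Then
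\begin{equation}\label{E:Kondo}
\begin{aligned}
-i\delta(c_\up^*)&=\big(\varepsilon+\tfrac12\Sigma_1^3\big)c^*_\up
+\tfrac12\Sigma_1^+c_\dn^*+\lambda b^*_{1\up},\\
-i\delta(c_\dn^*)&=\big(\varepsilon-\tfrac12\Sigma_1^3\big)c^*_\dn
+\tfrac12\Sigma_1^-c_\up^*+\lambda b^*_{1\dn}.
\end{aligned}
\end{equation}
So each $\Sigma_1^j$ is a linear combination of $1$ and the anticommutators
$\{c_{\sigma'},\delta(c^*_\sigma)\}$. By Lemma \ref{L:G} and Proposition
\ref{P:widen}, $\Sigma_1^j\in\cG((-4\kappa,4\kappa))$. For odd $\psi,\psi'$ we
have
$$[\{\psi,\psi'\},A]=[\psi,[\psi',A]_\theta]_\theta+[\psi',[\psi,A]_\theta]_\theta .$$
By Proposition \ref{P:widen} again, the commutator with $\Sigma_1^j$ maps
$\cG(I)\cap\Al$ into $\cG(I+(-4\kappa,4\kappa))$. Since
$[\Sigma^1_1,\Sigma^2_m]=i\Sigma^3_{m+1}$, and likewise after cyclic permutations
of the components, induction gives
$$\Sigma_m^j\in\cG\big((-4m\kappa,4m\kappa)\big).$$

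The numbers $w_x$ are distinct and nonzero. By Vandermonde's determinant, for
every $m$ each $S_x^j$ with $|x|\le1$ is a linear combination of
$\Sigma^j_m,\dots,\Sigma^j_{m+2d}$. It thus belongs to
$\cG((-4m\kappa,4m\kappa))$ for all $m$, and hence to $\cN$.

Next we apply Proposition \ref{P:widen} with $I=\R$ and $A=S_0^3$. By
\eqref{E:Kondo} and Lemma \ref{L:G}(2),
$$[\delta(c^*_\up),S_0^3]=-\tfrac i2w_0S_0^+c_\dn^*\in\cN,\qquad
[\delta(c^*_\dn),S_0^3]=\tfrac i2w_0S_0^-c_\up^*\in\cN .$$
Then $c_\sigma^*\in\cN$ by \eqref{E:slice}, and the operators of the wire are
obtained from \eqref{E:Duhamel} as before.
\end{proof}

\section{Non-radiating operators}

It remains to verify the assumption of Proposition \ref{P:criterion}. We move
outward from the contact through the spheres $\Gamma_n=\{x\in\Z^d:|x|=n\}$. The
neighbors of a point of $\Gamma_n$ lie in $\Gamma_{n-1}\cup\Gamma_{n+1}$, where
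$\Gamma_{-1}=\emptyset$. We begin with the simpler case.

\begin{proposition}\label{P:all}
Under the assumptions of Theorem \ref{T:Heis}, $\cN=\cA$.
\end{proposition}

\begin{proof}
By Proposition \ref{P:contactHeis}, it suffices to prove the following for
$n\ge1$: if $\cA_x\subset\cN$ for $|x|\le n$, then $\cA_y\subset\cN$ for
$y\in\Gamma_{n+1}$.

For a real function $f$ on $\Gamma_{n+1}$ write $S^j(f)=\sum_yf(y)S^j_y$. Let
$\mathcal F$ be the space of those $f$ for which $S^j(f)\in\cN$ for $j=1,2,3$.
The relation
\begin{equation}\label{E:su2}
[S^1(f),S^2(g)]=iS^3(fg)
\end{equation}
and its cyclic permutations show that $\mathcal F$ is an algebra.

For $x\in\Gamma_n$, let $f_x$ be the indicator function of the set of neighbors of
$x$ in $\Gamma_{n+1}$. By \eqref{E:Ninv}, $\delta(S_x^k)\in\cN$. After removing
the terms which are already known to lie in $\cN$, we get
$$\sum_{j\ne k}J_j\,[S^j_x,S^k_x]\,S^j(f_x)\in\cN\qquad(k=1,2,3).$$
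By \eqref{E:slice}, $J_jS^j(f_x)\in\cN$ for every $j$. Two of the $J_j$ are
nonzero, and the third component is supplied by \eqref{E:su2}. Thus
$f_x\in\mathcal F$.

Each $y\in\Gamma_{n+1}$ has a nonempty set of neighbors in $\Gamma_n$, and this
set determines $y$. Indeed, if it consists of one point $x$, then $y$ lies on a
coordinate axis and $y=\frac{n+1}{n}x$. If it has at least two points, then $y_i$
is the value of largest modulus among their $i$-th coordinates. So the functions
$f_x$ separate the points of the finite set $\Gamma_{n+1}$ and have no common
zero. Hence $\mathcal F$ contains all real functions on $\Gamma_{n+1}$.
\end{proof}

For the Hubbard model, $\cN=\cA$ can fail. Let $G$ be the group generated by the
permutations and the sign changes of the coordinates of $\Z^d$. If $v$ is
$G$-invariant, for instance constant, then every element of $\cN$ is
$G$-invariant. We shall use only sums over orbits of $G$, which are available for
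every $v$.

Let $h_S$ be the one-particle Hamiltonian of the sample,
$$(h_Sf)(x)=-\sum_{|y-x|=1}f(y)+v(x)f(x).$$
For a matrix $K$ on $\Z^d$ with finitely many nonzero entries, put
$q_\sigma(K)=\sum_{x,y}K(x,y)a^*_{x\sigma}a_{y\sigma}$. We identify functions on
$\Z^d$ with diagonal matrices. Recall that
$$[q_\sigma(K),q_\sigma(K')]=q_\sigma([K,K']),\qquad
[q_\sigma(K),a^*_\sigma(f)]=a^*_\sigma(Kf).$$

\begin{lemma}\label{L:orbits}
Under the assumptions of Theorem \ref{T:Hubbard}, $q_\sigma(\one_O)\in\cN$ for
every orbit $O$ of $G$ and both spins.
\end{lemma}

\begin{proof}
Let $\cK$ be the space of real, finitely supported functions $f$ on $\Z^d$ such
that $a^*_\sigma(f)\in\cN$ for both spins. By Proposition \ref{P:contactHub},
$\one_0\in\cK$. Denote by $\bar\sigma$ the spin opposite to $\sigma$. For
$f\in\cK$, the same proposition and \eqref{E:Ninv} show that $\cN$ contains
$$W_\sigma(f):=-i\delta(a^*_\sigma(f))-\lambda f(0)b^*_{1\sigma}
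=a^*_\sigma(h_Sf)+U\sum_xf(x)\,n_{x\bar\sigma}a^*_{x\sigma}.$$
For $f,g\in\cK$ we have
$\{a_\sigma(g),W_\sigma(f)\}=\la g,h_Sf\ra+Uq_{\bar\sigma}(fg)$. Hence
\begin{equation}\label{E:density}
q_\sigma(fg)\in\cN\qquad(f,g\in\cK,\ \sigma=\up,\dn).
\end{equation}
Taking the commutator with $a^*_\sigma(k)$, we see that $fgk\in\cK$ whenever
$f,g,k\in\cK$.

Call a finite set $O$ \emph{good} if $\one_O\in\cK$. By \eqref{E:density}, it is
enough to show that all orbits are good. Intersections of good sets are good, as
$\one_{O\cap O'}=\one_O\one_O\one_{O'}$, and then so are unions and differences.
If $f\in\cK$ and $f\ge0$, each level set $\{f=\mu\}$ with $\mu>0$ is good, since
its indicator function is an odd polynomial in $f$.

For a good set $O$, let $N_O(x)$ be the number of neighbors of $x$ in $O$ if
$x\notin O$, and let $N_O=0$ on $O$. Then $N_O\in\cK$, because
$$a^*_\sigma(N_O)=[q_\sigma(\one_O),W_\sigma(\one_O)]-W_\sigma(\one_O).$$

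The orbit $\{0\}$ is good. Assume that all orbits in
$\Gamma_0\cup\dots\cup\Gamma_n$ are good. Then
$\Gamma_{n+1}=\{N_{\Gamma_n}>0\}\setminus\Gamma_{n-1}$ is good. So, for each
$x\in\Gamma_{n+1}$, the set
$$\{x'\in\Gamma_{n+1}:\ N_O(x')=N_O(x)\text{ for all orbits }O\subset\Gamma_n\}$$
is good. It contains the orbit of $x$. To see that it equals this orbit, we show
that the numbers $N_O(x)$, $O\subset\Gamma_n$, determine the orbit of $x$.

For $j\ge1$ let $m_j(x)$ be the number of coordinates of $x$ of modulus $j$. These
numbers characterize the orbit. The point $x$ has $r=\sum_jm_j(x)$ neighbors $y$
in $\Gamma_n$, each obtained by lowering the modulus of one nonzero coordinate by
one. Summing over them, we get
\begin{equation}\label{E:deck}
\sum_ym_j(y)=(r-1)\,m_j(x)+m_{j+1}(x)\qquad(j\ge1).
\end{equation}
Both $r$ and the left-hand side are determined by the numbers $N_O(x)$. If $r=1$,
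then $x$ lies on a coordinate axis, and its orbit is determined. If $r\ge2$, then
\eqref{E:deck} determines all $m_j(x)$ by downward induction from
$m_{n+2}(x)=0$.
\end{proof}

Symmetric operators cannot single out one site of an orbit. They can, however,
carry a particle to that site from far away.

\begin{lemma}[transport from infinity]\label{L:transport}
Under the assumptions of Theorem \ref{T:Hubbard}, let $x\in\Z^d$ and
$\sigma\in\{\up,\dn\}$. There are sites $y_n$ with $|y_n|\to\infty$ and even
elements $Q_n\in\cN\cap\Al$ such that
$$a^*_{x\sigma}=[Q_n,a^*_{y_n\sigma}],\qquad
\sup_n\big(\|Q_n\|+\|\delta(Q_n)\|\big)<\infty .$$
\end{lemma}

\begin{proof}
The matrices $K$ with $q_\sigma(K)\in\cN$ form a Lie algebra $\mathcal L$. Let $P$
and $P'$ be the indicator functions of two different orbits. They belong to
$\mathcal L$ by Lemma \ref{L:orbits}. The Hubbard interaction commutes with
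$q_\sigma(P)$. So $-i\delta(q_\sigma(P))$ equals $q_\sigma([h_S,P])$, up to a
contact term which lies in $\cN$. Hence $[h_S,P]\in\mathcal L$. Since $PP'=0$,
$$[P',[h_S,P]]=P'h_SP+Ph_SP',\qquad
[P',[P',[h_S,P]]]=P'h_SP-Ph_SP' .$$
Therefore $Ph_SP'\in\mathcal L$. This matrix does not involve $v$, and it commutes
with the action of $G$.

Choose an index $i$ with $|x_i|$ maximal, and a unit vector $e$ along the $i$-th
axis with $x\cdot e\ge0$. Let $y_n=x+ne$, let $O_n$ be the orbit of $y_n$, and put
$P_n=\one_{O_n}$. These orbits are distinct. Define
$$K_n=(-1)^nP_0h_SP_1h_SP_2\cdots P_{n-1}h_SP_n,\qquad Q_n=q_\sigma(K_n).$$
For $n\ge2$ we have $K_n=-[K_{n-1},P_{n-1}h_SP_n]$. Thus $Q_n\in\cN$ for all
$n\ge1$.

The only neighbor of $y_n$ in $O_{n-1}$ is $y_{n-1}$. Indeed, every other neighbor
has a coordinate of modulus at least $|x_i|+n$, and no point of $O_{n-1}$ does.
Consequently $K_n\one_{y_n}=\one_x$, which is the required commutation relation.
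Since $K_n$ commutes with $G$, each of its columns indexed by $O_n$ has a single
nonzero entry, equal to one. So $Q_n$ is a sum of at most $2^dd!$ monomials
$a^*_{z\sigma}a_{z'\sigma}$. The bound follows, because
$\sup_z\|\delta(a_{z\sigma})\|<\infty$.
\end{proof}

\begin{proposition}[rigidity]\label{P:rigidity}
Under the assumptions of Theorem \ref{T:Hubbard} or of Theorem \ref{T:Heis}, every
non-radiating operator is a multiple of the identity.
\end{proposition}

\begin{proof}
Let $X$ be non-radiating with $\|X\|\le1$. We claim that
\begin{equation}\label{E:graded}
[A,X]=0\ \text{ for all even }A\in\cA,\qquad
[\psi,X]_\theta=0\ \text{ for all odd }\psi\in\cA .
\end{equation}
For the Heisenberg model this follows from Proposition \ref{P:all}. For the
Hubbard model, the operators of the wire lie in $\cN$, and $X^*$ is non-radiating
as well. In view of \eqref{E:adj}, it suffices to prove
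$[a^*_{x\sigma},X]_\theta=0$ for all $x$ and $\sigma$.

Take $y_n$ and $Q_n$ from Lemma \ref{L:transport}, and write
$\psi_n=a^*_{y_n\sigma}$. Since $X$ commutes with $Q_n$ and $\theta(X)=\pm X$,
\begin{equation}\label{E:move}
[a^*_{x\sigma},X]_\theta=\big[Q_n,[\psi_n,X]_\theta\big].
\end{equation}
Let $\rho>0$. By Kaplansky's density theorem there is $X_0\in\Al$ with
$\|X_0\|\le1$ and $\|(X-X_0)\Omega\|\le\rho$. Replacing $X_0$ by its even or odd
part, we may assume that it has the parity of $X$. Put $Z=X-X_0$. For large $n$
we have $[\psi_n,X_0]_\theta=0$, so $X$ may be replaced by $Z$ on the right of
\eqref{E:move}.

That side is then a sum of four terms $\pm R'ZR$, where $R$ and $R'$ are taken from
$1$, $\psi_n$, $Q_n$, $\psi_nQ_n$ and $Q_n\psi_n$. These elements and their images
under $\delta$ are bounded uniformly in $n$. By \eqref{E:right},
$$\|[a^*_{x\sigma},X]_\theta\,\Omega\|
\le C\big(\alpha^{-1}+e^{\alpha^2\beta^2/4}\rho\big),$$
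with $C$ independent of $\alpha$ and $\rho$. Let first $\rho\to0$ and then
$\alpha\to\infty$. Since $\Omega$ is separating, $[a^*_{x\sigma},X]_\theta=0$.
This proves \eqref{E:graded}.

If $X$ is even, \eqref{E:graded} says that $X\in\cM\cap\cM'=\C1$. If $X$ is odd,
it anticommutes with the odd elements of $\cA$, and by weak density with all odd
elements of $\cM$. In particular $X^*X+XX^*=0$, so $X=0$.
\end{proof}

Propositions \ref{P:criterion} and \ref{P:rigidity} together prove Theorems
\ref{T:Hubbard} and \ref{T:Heis}.\hfill\qed

\end{document}
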